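# Sharp asymptotic behaviour of the Heat Equation and of its entropy on periodic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of the Heat Equation on the universal cover of any closed manifold of nonpositive curvature. The entropy of the heat kernel is $ht+\frac r2\log t+c+o(1)$, where $r$ is the geometric rank. Solutions with compactly supported data approach the heat kernel times a bounded harmonic function, at the optimal $L^1$ speed $t^{-1/2}$. The same holds with $r=1$, and with no curvature assumption, on every regular cover of a closed manifold with acylindrically hyperbolic deck group, and there we also find the next term of the solution. The proofs use the entropy conditioned on the Poisson boundary and need no formula for the heat kernel.

## 1. Introduction

This article concerns the behaviour as $t\to\infty$ of the solutions $u(t)=P_tu_0$ of
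$$u_t=\Delta u\quad\text{in }(0,\infty)\times M,\qquad u(0)=u_0\in L^1(M).$$
The manifold $M$ is *periodic*: it is connected, complete and non-compact, and it has a discrete group $\Gamma$ of isometries with compact quotient. All infinite regular covers of closed manifolds are periodic.

When the Ricci curvature is nonnegative, $u$ is asymptotic in $L^1$ to its mass times the heat kernel [GPZ]. Vázquez [Va] found that this fails in $\mathbb H^d$, and Anker, Papageorgiou and Zhang [APZ] extended his results to symmetric spaces. Papageorgiou [Pa] identified the correct profile on those spaces, in which the mass is replaced by a function of the direction. Cañizo, Gárriz and Marín [CGM] then adapted the entropy method to $\mathbb H^d$ and obtained the speed $t^{-1/2}$.

These results in negative curvature rest on explicit information about the kernel, which is lost as soon as the metric is perturbed. We develop an entropy method that works on every periodic manifold. It gives the sharp speed for large classes of them, including manifolds that have flats or curvature of both signs.

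### 1.1. The heat kernel and the memory function

Let $p_t(x,y)$ be the heat kernel, fix $o\in M$, and write $p_t=p_t(o,\cdot)$. Let $X_t$ be the Brownian motion generated by $\Delta$, and let $\xi$ be its limit in the Poisson boundary $\mathcal B$. We use the following facts [K1, K2].

The variable $\xi$ is $\Gamma$-equivariant, is unchanged by time shifts, and generates the tail $\sigma$-field of $X$. Its law when $X_0=x$ is $\nu_x=K(x,\cdot)\nu_o$, where $K(\cdot,\xi)$ is positive and harmonic. Given $\xi$, the process $X$ is Markov with transition density
$$q^\xi_t(x,y)=p_t(x,y)K(y,\xi)/K(x,\xi).$$

The *memory* of the initial datum, and its harmonic extension, are
$$\varphi(\xi)=\int_M K(y,\xi)u_0(y)\,dy,\qquad \Phi(x)=\int_{\mathcal B}\varphi\,d\nu_x .$$
In $\mathbb H^d$, $\varphi$ is the memory function of [CGM]. For compactly supported data their profile differs from $\Phi p_t$ by an exponentially small amount in $L^1$. We measure convergence by
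$$\operatorname{Err}(t)=\|u(t)-\Phi p_t\|_{L^1}^2+\int_M\Big|\frac{u(t)}{p_{t+1}}-\Phi\Big|^2p_{t+1}.$$
If $u_0$ is a compactly supported probability density, then $\Phi$ is bounded below, so the second term controls the entropy of $u(t)$ relative to $\Phi p_{t+1}$.

### 1.2. The entropy

Let $D$ be a Dirichlet fundamental domain for $\Gamma$ and $m$ its normalised volume. Put
$$H(t)=-\int_D\int_M p_t(x,y)\log p_t(x,y)\,dy\,dm(x),\qquad h=\lim_{t\to\infty}\frac{H(t)}t,\qquad \mathcal E(t)=H(t)-ht .$$
The number $h$ is Kaimanovich's entropy [K1]. The function $H$ is concave, and primes denote right derivatives.

The *excess entropy* $\mathcal E$ measures how far heat spreads once $\xi$ is known. We show that $\mathcal E'$ controls $\operatorname{Err}$, and then that the conditioned heat spreads like a Gaussian in $r$ dimensions.

### 1.3. Main results

The *rank* of a nonpositively curved manifold is the least dimension of the space of parallel Jacobi fields along a geodesic.

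**Theorem 1.1 (Nonpositive curvature).** *Let $M$ be the universal cover of a closed manifold of nonpositive sectional curvature, and let $r$ be its rank.*

**(a)** *There is $c\in\mathbb R$ such that, as $t\to\infty$,*
$$H(t)=ht+\frac r2\log t+c+o(1),\qquad H'(t)=h+\frac r{2t}+o\Big(\frac1t\Big).$$

**(b)** *If $u_0$ is supported in $B(o,R)$, then $\operatorname{Err}(t)\le C_R\|u_0\|_{L^1}^2/t$ for $t\ge2$. In particular,*
$$\|u(t)-\Phi p_t\|_{L^1}\lesssim t^{-1/2}.$$

**(c)** *For some $u_0\in C_c^\infty(M)$ one has $\|u(t)-\Phi p_t\|_{L^1}\gtrsim t^{-1/2}$ for all $t\ge2$.*

Part (a) is a counterpart for heat of Knieper's theorem [Kn], in which the rank gives the polynomial correction to volume growth.

A group acts *acylindrically* on a metric space if for each $K$ there are $R_0,N_0$ such that at most $N_0$ elements move by at most $K$ both of any two points at distance $\ge R_0$. It is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a geodesic Gromov hyperbolic space [Os]. Examples include non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\operatorname{Out}(F_n)$ for $n\ge2$.

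**Theorem 1.2 (Arbitrary curvature).** *Let $M$ be periodic with $\Gamma$ acylindrically hyperbolic. Then (a)–(c) hold with $r=1$. Moreover, for each compactly supported $u_0$ there is $\psi\in L^2(\nu_o)$, with harmonic extension $\Psi$, such that*
$$\big\|u(t)-\Phi p_t-\Psi\,(p_{t+1}-p_t)\big\|_{L^1}=o(t^{-1/2}),\qquad \sqrt t\,\|u(t)-\Phi p_t\|_{L^1}\to\kappa\|\psi\|_{L^1(\nu_o)},\tag{1.1}$$
*where $\kappa>0$ does not depend on $u_0$.*

*More generally, (a)–(c) hold with $r=k+1$ if $\Gamma$ has a central subgroup $Z\cong\mathbb Z^k$ such that $\Gamma/Z$ is acylindrically hyperbolic, and a quasimorphism $\mathsf q:\Gamma\to\mathbb R^k$ with $\mathsf q(zg)=z+\mathsf q(g)$ for $z\in Z$.*

Thus, for acylindrically hyperbolic $\Gamma$, the first correction to the profile is a time delay that depends on the direction.

**Corollary 1.3.** *Take any Riemannian metric on a closed $3$-manifold whose fundamental group is not virtually solvable. Then (a)–(c) hold on the universal cover, with $r=2$ if the manifold is finitely covered by a circle bundle, and $r=1$ otherwise.*

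**Theorem 1.4 (General periodic manifolds).** *On every periodic manifold, $\|u(t)-\Phi p_t\|_{L^1}\to0$ for all $u_0\in L^1$, and $\operatorname{Err}(t)\lesssim\mathcal E'(t-1)$ for compactly supported $u_0$. The following hold for $t\ge2$.*

1. *If $\Gamma$ is non-amenable, then $\mathcal E(t)\ge\frac12\log t-C$.*
2. *If $\Gamma$ is isomorphic to a discrete Zariski dense subgroup of a connected semisimple real linear group of real rank $r$ without compact factors, then $\mathcal E(t)\le\frac r2\log t+C$.*
3. *If $\Gamma$ has the rapid decay property, then $\mathcal E(t)\le C\log t$.*

*In cases 2 and 3, compactly supported data satisfy $\operatorname{Err}(t)\lesssim t^{-1}\log t$ and $\int_2^T\operatorname{Err}\lesssim\log T$.*

We do not know whether the logarithm in the pointwise bound can be removed. Some hypothesis on $\Gamma$ is needed for (a). For a lattice of Sol one has $h=0$, while exponential volume growth forces $H(t)\gtrsim t^{1/3}$.

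Several ingredients come from the theory of random walks.

- Conditional entropy is Kaimanovich's tool for identifying the Poisson boundary [K3]. That purpose only requires $\mathcal E(t)=o(t)$.
- Entropy increments were used to control gradients in [EK, BDKY]. Theorem 2.2 is a conditional version of this idea.
- Section 3 adapts the counting argument of Maher and Tiozzo [MT], the Schottky sets of [Go], and the variance argument of Mathieu and Sisto [MS]. Related ways of locating a walk from its limit appear in [CFFT].
- The inequality behind Theorem 1.4(3) is essentially that of [ALSW].

The existence of the limit in (a) comes from a comparison of two distant time scales, carried out in Section 4.

### 1.4. Organisation of the article

Section 2 contains the entropy estimate. Section 3 bounds $\mathcal E$ from above. Section 4 finds its exact behaviour and the second term of the solution. The main results are deduced in Section 5, and the Appendix contains two auxiliary bounds.

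## 2. Convergence via entropy estimates

### 2.1. Notation and standard facts

The manifold has bounded geometry. Hence its volume growth is at most exponential, $p_s$ has two-sided Gaussian bounds locally uniformly in $s>0$, and the Harnack inequality [LY] gives
$$p_s(y,\cdot)\le C_R\,p_{s+1}(x,\cdot),\qquad \nu_y\le C_R\,\nu_x\qquad(s\ge1,\ d(x,y)\le R).\tag{2.1}$$

For Brownian motion started at $o$, the ratio $p_n(x,X_{n+j})/p_{n+j}(o,X_{n+j})$ is a backward martingale in $n$ with limit $K(x,\xi)$. Therefore, for fixed $x$ and $j$,
$$\|q_n^\xi(x,\cdot)-q^\xi_{n+j}(o,\cdot)\|_{L^1}\to0\quad\text{in }\nu_o\text{-measure}.\tag{2.2}$$

From now on $X_0$ has law $m$, and $\mathcal G_t=\sigma(\xi,\,X_s:s\le t)$. Define $\gamma(x)\in\Gamma$ almost everywhere by $x\in\gamma(x)D$, and put
$$\gamma_n=\gamma(X_n),\qquad\gamma_{i,j}=\gamma_i^{-1}\gamma_j .$$
Let $|g|$ be a word length on $\Gamma$. Given the past, $|\gamma_{n,n+1}|$ has uniformly bounded exponential moments of every order.

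The chain $\gamma_n^{-1}X_n$ on $D$ preserves $m$ and satisfies Doeblin's condition. So the shift $X\mapsto\gamma_1^{-1}X_{1+\cdot}$ is measure preserving and ergodic. Also, the $m$-average of a bounded invariant function $f$ is $\lim_{s\to\infty}P_sf$. It follows that $H$ does not depend on the choice of $\Gamma$, and that it is additive under Riemannian products.

We write $\mathsf S$, $\operatorname{Ent}$ and $I$ for Shannon entropy, differential entropy and mutual information. A random element $g$ of a finitely generated group satisfies $\mathsf S(g)\le C(1+\mathbb E|g|)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to random variables.

### 2.2. The entropy estimate

**Lemma 2.1.** *The function $\mathcal E$ is concave and nondecreasing, $\mathcal E'(t)\to0$, and*
$$I(X_s;X_{s+t}\mid\mathcal G_0)=\mathcal E(s+t)-\mathcal E(t)\qquad(s,t>0).\tag{2.3}$$
*Moreover $\mathcal E(n)\le\mathsf S(\gamma_n\mid\xi)+C$ for integers $n\geq1$.*

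*Proof.* By stationarity, $I(X_s;X_{s+t}\mid X_0)=H(s+t)-H(t)$. By the Markov property, $X_{s+t}$ can be replaced here by the whole path after time $s+t$. So this quantity decreases in $t$ to $I(X_s;\xi\mid X_0)$. Since $H$ is continuous, it is concave, and the limit is $sh$. The chain rule now gives (2.3), and (2.3) gives monotonicity.

Next,
$$\mathcal E(n+1)-\mathcal E(1)=I(X_n;X_{n+1}\mid\mathcal G_0)\le\mathsf S(\gamma_n\mid\xi)+I(X_n;X_{n+1},\xi\mid X_0,\gamma_n).$$
The Markov property removes $\xi$ from the last term. That term is then at most the supremum over $x,x'\in D$ of the entropy of $p_1(x,\cdot)$ relative to $p_1(x',\cdot)$, which is finite. ∎

**Theorem 2.2.** *If $u_0$ is supported in $B(o,R)$, then $\operatorname{Err}(t)\le C_R\|u_0\|_{L^1}^2\,\mathcal E'(t-1)$ for $t\ge2$.*

*Proof.* Assume $\|u_0\|_{L^1}=1$ and put $T=t+2$. Let $f$ be one of $u(1)$, $p_1$, $p_2$. By (2.1), the variable $F=f(X_3)/p_3(X_0,X_3)$ is bounded. Bayes' formula gives
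$$\mathbb E[F\mid\mathcal G_0,X_T]=\frac{P_{t-1}f(X_T)}{p_T(X_0,X_T)},\qquad \mathbb E[F\mid\mathcal G_0]=\beta\int_M fK(\cdot,\xi),\qquad\beta=\frac1{K(X_0,\xi)} .$$
For the three choices of $f$, call the first expression $A$, $B_0$, $B_1$. The second is then $\varphi\beta$, $\beta$, $\beta$. Pinsker's inequality and (2.3) yield
$$\|A-\varphi\beta\|_2^2+\|B_0-\beta\|_2^2+\|B_1-\beta\|_2^2\le C\,I(X_3;X_T\mid\mathcal G_0)\le3C\,\mathcal E'(t-1).\tag{2.4}$$
By (2.1), the variables $\varphi$, $\beta$, $1/\beta$, $B_1$ and $A/B_1$ are bounded.

Since $\mathbb E[\varphi\mid X_0,X_T]=\Phi(X_T)$, Jensen's inequality gives
$$\|u(t)-\Phi p_t\|_{L^1}=\|A-\Phi(X_T)B_0\|_1\le\|A-\varphi B_0\|_1,$$
$$\int\Big|\frac{u(t)}{p_{t+1}}-\Phi\Big|^2p_{t+1}\le\mathbb E\Big[B_1\Big(\frac A{B_1}-\varphi\Big)^2\Big].$$
Both are controlled by (2.4). For the second, use $\beta(A/B_1-\varphi)=(A/B_1)(\beta-B_1)+A-\varphi\beta$. ∎

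## 3. Upper bounds for the excess entropy

### 3.1. Coordinates

We call $a:\Gamma\to\mathbb R^r$ a *coordinate* if the following bounds hold uniformly in $g,g',n,n'$.

- **(C1)** $|a(gg')-a(g')|+|a(g'g)-a(g')|\le C|g|$.
- **(C2)** $\|a(\gamma_{n+n'})-a(\gamma_n)-a(\gamma_{n,n+n'})\|_2\le C$.
- **(C3)** $\mathsf S(\gamma_n\mid\xi,\lfloor a(\gamma_n)\rfloor)\le C$, with integer parts taken componentwise.

We will use Doeblin's splitting. Choose $\epsilon_0>0$ with $p_1(x,y)\,dy\ge2\epsilon_0m$ for $x\in D$. The chain $(X_n)$ can be realised so that each step is, independently with probability $\epsilon_0$, a *reset*, at which $X_{n+1}$ is drawn uniformly from $\gamma_nD$. The values of $\gamma_n$ at successive resets form a random walk on $\Gamma$. Its independent increments have full support and an exponential moment.

**Lemma 3.1.** *If $a$ is a coordinate, there is $\ell\in\mathbb R^r$ with $\|a(\gamma_n)-n\ell\|_2\le C\sqrt n$ for $n\geq1$. Moreover $\mathcal E(t)\le\frac r2\log t+C$ for $t\ge1$.*

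*Proof.* By (C2) the means are additive up to a bounded error, so $\mathbb Ea(\gamma_n)=n\ell+O(1)$.

Start two chains at points of $D$, with the same reset times and the same increments after the first reset. By (C1), the function $x\mapsto\mathbb E_xa(\gamma_{n'})$ has oscillation at most $C$ on $D$. Let $s(n)$ be the standard deviation of one component of $a(\gamma_n)$. Its covariance with the same component of $a(\gamma_{n,n+n'})$ is therefore $O(s(n))$, and (C2) gives
$$s(n+n')\le\sqrt2\max\{s(n),s(n')\}+C.$$
Iterating over dyadic scales gives $s(n)\le C\sqrt n$.

An integer variable of variance $O(n)$ has entropy at most $\frac12\log n+C$. Now apply (C3) and Lemma 2.1. ∎

### 3.2. Acylindrically hyperbolic groups

Let $\Gamma,Z,\mathsf q$ be as in Theorem 1.2, allowing $k=0$. Let $\Gamma/Z$ act acylindrically and non-elementarily on a geodesic $\delta$-hyperbolic space with base point $y$. We write $(\cdot|\cdot)_w$ for the Gromov product, and omit $w$ when $w=y$.

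**Proposition 3.2.** *The map $a(g)=(d(y,gy),\mathsf q(g))\in\mathbb R\times\mathbb R^k$ is a coordinate, and the first component $\ell_0$ of $\ell$ is positive.*

*Proof.* Property (C1) is immediate, and $\ell_0>0$ by Lemma A.1.

*Step 1: aligned points.* Take three independent loxodromic elements $f_1,f_2,f_3$ and put $\mathcal V=\{f_1^p,f_2^p,f_3^p\}\subset\Gamma$. For $i\ne j$, the products $(f_i^py|f_j^py)$ and $(f_i^{-p}y|f_j^{-p}y)$ are bounded in $p$. So there is $K_0$, independent of $p$, such that for all points $w,w'$,
$$\text{some }v\in\mathcal V\text{ satisfies }(w|vy)\le K_0\text{ and }(w'|v^{-1}y)\le K_0.\tag{3.1}$$
Indeed, by hyperbolicity each of the two conditions excludes at most one $v$.

Put $K_1=K_0+\delta$. Call $(w_0,w_1,w_2,w_3)$ *aligned* if $(w_0|w_2)_{w_1}\le K_1$ and $(w_1|w_3)_{w_2}\le K_1$. Suppose also that $d(w_1,w_2)>2K_1+\delta$. Then $(w_2|w_3)_{w_1}>K_1+\delta$, so hyperbolicity and symmetry give
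$$(w_0|w_3)_{w_1}\le K_1+\delta,\qquad(w_0|w_3)_{w_2}\le K_1+\delta.\tag{3.2}$$

Suppose now that $(y,gy,gvy,w)$ and $(y,g'y,g'vy,w)$ are aligned and $\lfloor a(g)\rfloor=\lfloor a(g')\rfloor$. By (3.2), all four middle points lie near a geodesic from $y$ to $w$. Also $d(y,gvy)$ is within $2K_1$ of $d(y,gy)+d(y,vy)$, and likewise for $g'$. Hence $g^{-1}g'$ moves $y$ and $vy$ by at most a constant $K_2$ independent of $p$.

Fix $p$ so large that acylindricity applies with this $K_2$. An element $g$ is determined by $gZ$ and $\lfloor\mathsf q(g)\rfloor$. Therefore
$$\text{given }v,\ w,\ \lfloor a(g)\rfloor,\text{ at most }N_0\text{ elements }g\text{ make }(y,gy,gvy,w)\text{ aligned.}\tag{3.3}$$

*Step 2: an aligned step occurs soon after time $n$.* Let $N_*$ be the least $N$ for which some $l\in[n,n+N)$ satisfies
$$\gamma_{l,l+1}\in\mathcal V,\qquad(y,\gamma_ly,\gamma_{l+1}y,\gamma_jy)\text{ is aligned for all }j\ge n+N.\tag{3.4}$$
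We claim that $\mathbb P(N_*>N)\le Ce^{-c\sqrt N}$, uniformly in $n$.

Let $L=\lfloor\sqrt N\rfloor$ and fit disjoint blocks of $2L+1$ steps into $[n,n+N]$. Call a block with middle step $l\to l+1$ *successful* if $v=\gamma_{l,l+1}\in\mathcal V$ and
$$(\gamma_{l,l-L}y\,|\,vy)\le K_0,\qquad(\gamma_{l+1,l+1+L}y\,|\,v^{-1}y)\le K_0 .$$
For $x\in D$ we have $p_1(x,x')\,dx'\ge\epsilon_1\sum_{v\in\mathcal V}vm$. From the initial law $vm$, the later increments have a law independent of $v$. So by (3.1), a block is successful with probability at least $\epsilon_1$, given the path up to time $l$.

Outside an event of probability $Ce^{-c\sqrt N}$, some block is therefore successful. By Lemma A.1 we may also assume, in every block, that
$$(\gamma_{l,l-L}y|\gamma_{l,0}y)>K_1,\qquad(\gamma_{l+1,l+1+L}y|\gamma_{l+1,j}y)>K_1\quad(j\ge l+1+L).$$
In a successful block, hyperbolicity then gives $(\gamma_{l,0}y|vy)\le K_1$ and $(\gamma_{l+1,j}y|v^{-1}y)\le K_1$. This is (3.4), and the claim follows.

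*Step 3: conclusion.* By the claim and Hölder's inequality, the length $\Lambda_*=\sum_{i<N_*}|\gamma_{n+i,n+i+1}|$ is bounded in $L^2$. Take the first $l$ satisfying (3.4) with $N=N_*$, and put $g=\gamma_l$, $v=\gamma_{l,l+1}$.

The defect in (C2) is bounded for $\mathsf q$. For the first component its absolute value is $2(y|\gamma_{n+n'}y)_{\gamma_ny}$, which is at most $C(1+\Lambda_*)$. This follows from (3.2) if $n'\ge N_*$, and from the triangle inequality otherwise. So (C2) holds.

For (C3), the variables $v$, $\gamma_n^{-1}g$ and $\lfloor a(g)\rfloor-\lfloor a(\gamma_n)\rfloor$ have bounded entropy. For fixed $v$ and $\mathbf b\in\mathbb Z^r$, consider
$$\{g':\lfloor a(g')\rfloor=\mathbf b,\ (y,g'y,g'vy,\gamma_jy)\text{ is aligned for all large }j\}.$$
This set depends only on the tail of the path, hence on $\xi$. It has at most $N_0$ elements by (3.3). So $\mathsf S(g\mid\xi,v,\lfloor a(g)\rfloor)\le\log N_0$, and (C3) follows. ∎

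### 3.3. Subgroups of semisimple groups

Let $\Gamma\subset G$ be as in Theorem 1.4(2). Write $G=\mathsf K\mathsf A\mathsf N$, with minimal parabolic subgroup $\mathsf P$ and opposite unipotent group $\mathsf N^-$. Let $y$ be the base point of $G/\mathsf K$.

We use two results on Zariski dense random walks with an exponential moment [BQ, Chapters 10 and 14]. First, the walk has a limit flag $\eta\in G/\mathsf P$. Second, by Guivarc'h's theorem, the distance from $\eta$ to any translate of the complement of the open Bruhat cell has a uniformly bounded moment of some negative order. Thus, for any fixed $\mathsf k\in\mathsf K$, almost surely $\mathsf k\eta=\bar n\mathsf P$ with $\bar n\in\mathsf N^-$, and
$$\mathbb E\,d(y,\bar ny)^2\le C.\tag{3.5}$$

We apply this to the walk at reset times. Reset labels do not affect the future given the current position, so they do not enlarge the tail $\sigma$-field. Hence $\eta$ is an equivariant function of $\xi$.

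**Proposition 3.3.** *The Cartan projection $a:\Gamma\to\mathfrak a\cong\mathbb R^r$ is a coordinate.*

*Proof.* Property (C1) is standard. Write $\gamma_n=\mathsf ke^{a}\mathsf k'$ with $a=a(\gamma_n)$, and $\mathsf k'\gamma_n^{-1}\eta=\bar n\mathsf P$. By (2.1), the law of $\gamma_n^{-1}\eta$ given the past is at most $C$ times that of $\eta$. So this $\bar n$ also satisfies (3.5).

Write $\mathsf ke^a\bar ne^{-a}=\mathsf k_\eta b$ with $\mathsf k_\eta\in\mathsf K$ and $b\in\mathsf A\mathsf N$. Then $\mathsf k_\eta\mathsf P=\eta$. The displacement of an isometry is nonincreasing along a ray whose endpoint it fixes. Applying this to $b$ and to $\bar n$ gives
$$d(be^ay,e^ay)\le d(by,y)=d(\bar ne^{-a}y,e^{-a}y)\le d(\bar ny,y).$$
Since $\gamma_ny=\mathsf ke^ay$ and $\mathsf ke^a\bar ny=\mathsf k_\eta be^ay$, we obtain
$$d(\gamma_ny,\mathsf k_\eta e^ay)\le2\,d(y,\bar ny).\tag{3.6}$$
The point $\mathsf k_\eta e^ay$ depends only on $\eta$ and $a$. By discreteness, at most $Ce^{CJ}$ elements of $\Gamma$ send $y$ into a given ball of radius $J$. So (3.5) and (3.6) imply (C3).

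The vector Busemann function $A_\eta$, which equals $a'$ on $\mathsf k_\eta\mathsf Ne^{a'}y$, is Lipschitz, and its differences are equivariant. By (3.6) and stationarity,
$$a(\gamma_{i,j})=A_\eta(\gamma_jy)-A_\eta(\gamma_iy)+O_{L^2}(1)\qquad(i\le j).$$
This gives (C2). ∎

**Corollary 3.4.** *On a symmetric space of non-compact type and rank $r$, the function $\mathcal E(t)-\frac r2\log t$ is nondecreasing and has a finite limit.*

*Proof.* The space has a cocompact lattice [Bo], which is Zariski dense. So the function is bounded above by Lemma 3.1 and Proposition 3.3.

Here $\mathcal B=G/\mathsf P$ and $K(\cdot,\eta)=e^{2\rho(A_\eta)}$, where $\rho$ is the half-sum of the positive roots [Fu]. The map $A_\eta$ is a Riemannian submersion with $\Delta A_\eta=-2\rho$. Hence, given $\mathcal G_0$, the process $A_\eta(X_t)$ is a Euclidean Brownian motion with drift $2\rho$. By (2.3) and data processing,
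$$\mathcal E(s+t)-\mathcal E(t)\ge\frac r2\log\frac{s+t}t.\qquad∎$$

### 3.4. Groups with rapid decay

Rapid decay means that, for some $s$, convolution by any $f$ has norm at most $C\|(1+|\cdot|)^sf\|_{\ell^2}$ on $\ell^2(\Gamma)$.

**Proposition 3.5.** *In this case $\mathcal E(t)\le2s\log t+C$ for $t\geq1$.*

*Proof.* Let $\mu_n$ be the law of $\gamma_n$. By backward martingale convergence,
$$\Xi(g):=\int\sqrt{K(go,\cdot)}\,d\nu_o=\lim_{T\to\infty}\int_M\sqrt{p_T(go,\cdot)\,p_T(o,\cdot)}.$$
The representation $L^2(M)$ is a multiple of $\ell^2(\Gamma)$. So rapid decay and Fatou's lemma give $\sum_g\sqrt{\mu_n(g)}\,\Xi(g)\le Cn^s$.

By (2.1), $\mathbb P(\gamma_n=g\mid\xi)\le C\mu_n(g)K(go,\xi)$. Jensen's inequality now gives
$$\mathsf S(\gamma_n\mid\xi)\le2\log\mathbb E\sum_g\sqrt{\mathbb P(\gamma_n=g\mid\xi)}\le2s\log n+C.$$
Apply Lemma 2.1. ∎

## 4. The exact behaviour of the entropy

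### 4.1. Random shifts

Let $Z\cong\mathbb Z^k$ be a central subgroup of $\Gamma$, possibly trivial, with basis $z_1,\dots,z_k$. Put $r=k+1$, and let $z_0$ be the identity. For $\mathbf u=(\mathbf u_0,\dots,\mathbf u_k)\in\mathbb N^r$ write $|\mathbf u|=\sum\mathbf u_i$ and $z^{\mathbf u}=\prod z_i^{\mathbf u_i}$.

**Lemma 4.1.** *From any starting point, and for $|\mathbf u|\le n$, the entropy of the law of $z^{\mathbf u}X_{2n-|\mathbf u|}$ relative to that of $X_{2n}$ is at most $C|\mathbf u|^2/n$.*

*Proof.* A central element has bounded displacement, so $p_1(z_ix,\cdot)\le Cp_2(x,\cdot)$. In the chain $X_0,X_2,\dots,X_{2n}$, choose $|\mathbf u|$ steps uniformly at random. For each $i$, use the kernel $p_1(z_ix,\cdot)$ at $\mathbf u_i$ of these steps. The kernels commute, so the endpoint has the required law.

For a fixed set $J$ of chosen steps, the density $L_J$ of the modified chain is a product of bounded factors, each of conditional mean one. Hence $\mathbb E[L_JL_{J'}]\le C^{|J\cap J'|}$. The average of this bound over independent $J,J'$ is at most $(1+C|\mathbf u|/n)^{|\mathbf u|}$. Relative entropy is at most the logarithm of the second moment of the density. ∎

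In particular, bounded harmonic functions are $Z$-invariant, so $Z$ acts trivially on $\mathcal B$.

Let $U$ be uniform on $\{0,\dots,N-1\}^r$ and independent of $X$. Assume $rN\le n$ and $t<n$, and put
$$\tau=2n-|U|,\qquad X^*=z^UX_\tau,\qquad X^-=z^UX_{\tau-t}.$$
Given $(U,X_0,X^*)$, the law of $\xi$ is $\nu_{X^*}$. So Lemma 4.1 gives
$$I(U;X^*\mid\mathcal G_0)\le I(U;X^*\mid X_0)\le CN^2/n.$$
By (2.3), $I(X^-;X^*\mid U,\mathcal G_0)\le\mathcal E(2n)-\mathcal E(t)$. Adding these two bounds, the chain rule gives
$$I(X^-;X^*\mid\mathcal G_0)\le\mathcal E(2n)-\mathcal E(t)+CN^2/n.\tag{4.1}$$

### 4.2. A harmonic coordinate

For the rest of Section 4 we work in the setting of Proposition 3.2. Let $e_0,\dots,e_k$ be the standard basis of $\mathbb R^r$.

**Lemma 4.2.** *There is a $\Gamma$-invariant function $c:M\times M\times\mathcal B\to\mathbb R^r$ such that, almost everywhere and with $\xi$ omitted from the notation,*
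$$c(x,x')+c(x',x'')=c(x,x''),\qquad c(x,z_ix')=c(x,x')+e_i\quad(1\le i\le k),\tag{4.2}$$
*and such that $\mathsf M_n=c(X_0,X_n)-n\ell$ is a square integrable $(\mathcal G_n)$-martingale.*

*Proof.* We first make $a$ exactly additive. For $g,g'\in\Gamma$, consider the functions
$$\xi\mapsto\mathbb E_o^\xi\big[a(g^{-1}\gamma_N)-a(g'^{-1}\gamma_N)\big],$$
where $\mathbb E_x^\xi$ refers to the conditioned process started at $x$. By (C1) they are bounded by $C|g^{-1}g'|$. Take weak-$*$ limits in $L^\infty(\mathcal B)$ along one sequence $N\to\infty$, for all pairs $g,g'$. Let $b(x,x')$ be the limit for $g=\gamma(x)$, $g'=\gamma(x')$.

Then $b$ satisfies (4.2). By (2.2), changing the starting point or shifting $N$ by a constant does not change the limit. This shows that $b$ is $\Gamma$-invariant. It also shows that $b(X_0,X_n)$ is the weak $L^2$ limit of $\mathbb E[a(\gamma_N)-a(\gamma_{n,N})\mid\mathcal G_n]$. By (C2), $\|b(X_0,X_n)-a(\gamma_n)\|_2\le C$, and so
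$$\|b(X_0,X_n)-n\ell\|_2\le C\sqrt n.\tag{4.3}$$

We now add a corrector, in the manner of Gordin's martingale approximation. Put
$$F_i(x)=\mathbb E_x^\xi\,b(x,X_i),\qquad c_i(x,x')=b(x,x')+F_i(x')-F_i(x).$$
Each $c_i$ is invariant. It satisfies (4.2), because $Z$ acts trivially on $\mathcal B$. Put
$$d_i=c_i(X_0,X_1)-(F_{i+1}-F_i)(X_0).$$
The $j$-th increment of the martingale $\mathbb E[b(X_0,X_N)\mid\mathcal G_j]$ is a shifted copy of $d_{N-j}$. By (4.3), $\sum_{i<N}\|d_i\|_2^2\le CN$. Hence
$$\frac1N\sum_{i<N}d_i=\frac1N\sum_{i<N}c_i(X_0,X_1)-\frac{F_N(X_0)}N$$
is bounded in $L^2$ and has mean zero given $\mathcal G_0$. Also $F_N(X_0)/N\to\ell$ in $L^2$, again by (4.3).

By Mazur's lemma, convex combinations of these averages of the $c_i(X_0,X_1)$ converge in $L^2$ and almost surely. The law of $(X_0,X_1,\xi)$ is equivalent to the product measure on $D\times M\times\mathcal B$. So the limit defines an invariant function $c$ satisfying (4.2), with $\mathbb E[c(X_0,X_1)\mid\mathcal G_0]=\ell$. The Markov property completes the proof. ∎

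The increments of $\mathsf M$ are stationary and ergodic. Let $\Sigma$ be their covariance matrix. By the ergodic theorem, the variance and Lindeberg conditions of the martingale central limit theorem [HH, Chapter 3] hold almost surely. Therefore
$$\text{given }\mathcal G_0,\ \mathsf M_n/\sqrt n\text{ converges in law to a centred Gaussian }\mathsf G\text{ of covariance }\Sigma.\tag{4.4}$$

### 4.3. Comparison of two time scales

**Theorem 4.3.** *The matrix $\Sigma$ is invertible, and $\Theta(t)=\mathcal E(t)-\frac r2\log t$ has a finite limit.*

*Proof.* Fix an integer $t\ge1$, a large $L$ and $\epsilon>0$. We use Section 4.1 with $N=\lfloor\epsilon\sqrt{2n}\rfloor$ and let $n\to\infty$. Write $\zeta_j=c(X_0,X_j)$. Let $W$ be an independent uniform variable on $[0,L]\times[0,1)^k$, and put
$$Y=c(X_0,X^*)+W=\zeta_\tau+\sum_{i\ge1}U_ie_i+W.$$
Data processing and the chain rule give
$$I(X^-;X^*\mid\mathcal G_0)\ \ge\ I(X^-;Y\mid\mathcal G_0)\ \ge\ I(\zeta_{2n};Y\mid\mathcal G_0)+\operatorname{Ent}(Y\mid X)-\operatorname{Ent}(Y\mid X^-,\mathcal G_0),\tag{4.5}$$
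where $X$ is the whole path. We estimate the three terms in turn.

*First term.* Let $Q$ be uniform on $[0,1]^r$ and independent of $\mathsf G$. Put $\tilde Q=-(\sum_iQ_i)\ell+\sum_{i\ge1}Q_ie_i$, which is uniform on a parallelepiped of volume $\ell_0$. We have $\|\mathsf M_{2n}-\mathsf M_\tau\|_2=O(\sqrt N)$. So by (4.4), the conditional law of
$$(2n)^{-1/2}(\zeta_{2n}-2n\ell,\ Y-2n\ell)$$
converges in probability to the law of $(\mathsf G,\mathsf G+\epsilon\tilde Q)$. Mutual information is lower semicontinuous under weak convergence. By Fatou's lemma,
$$\liminf_n I(\zeta_{2n};Y\mid\mathcal G_0)\ge\operatorname{Ent}(\mathsf G+\epsilon\tilde Q)-r\log\epsilon-\log\ell_0 .$$

*Second term.* Let $R_L$ be the number of $j\ge0$ with $\zeta_j^0\in[Y^0-L,Y^0]$, where the superscript denotes the $e_0$-component. Given $X$ and $Y$, each value of $\tau$ is compatible with at most one value of $U$. So the density of $Y$ given $X$, evaluated at $Y$, is at most $R_L/(N^rL)$. By Lemma A.2,
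$$\operatorname{Ent}(Y\mid X)\ge r\log N+\log\ell_0-\delta_L,$$
where $\delta_L\to0$ as $L\to\infty$, uniformly in the other parameters.

*Third term.* The variable $Y-c(X_0,X^-)$ has the law of $\zeta_t+W$. Gaussians maximise entropy for a given covariance, so
$$\operatorname{Ent}(Y\mid X^-,\mathcal G_0)\le\tfrac12\log\det\big(2\pi e(t\Sigma+L^2\mathrm{Id})\big).$$

Insert these three bounds into (4.5) and use (4.1). Since $\mathcal E$ is monotone, the upper and lower limits of $\Theta$ can be computed along even integers. We obtain
$$\liminf_{s\to\infty}\Theta(s)\ge\Theta(t)+\operatorname{Ent}(\mathsf G+\epsilon\tilde Q)-\tfrac12\log\det\Big(2\pi e\Big(\Sigma+\frac{L^2}t\mathrm{Id}\Big)\Big)-\delta_L-C\epsilon^2.$$

In particular $\Theta$ is bounded below at infinity. It is bounded above by Lemma 3.1. If $\Sigma$ were singular, the right side would tend to $+\infty$ with $t$, which is impossible. So $\Sigma$ is invertible, and
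$$\operatorname{Ent}(\mathsf G+\epsilon\tilde Q)\ge\operatorname{Ent}(\mathsf G)=\tfrac12\log\det(2\pi e\Sigma).$$
Let $t\to\infty$, then $L\to\infty$ and $\epsilon\to0$. We get $\liminf\Theta\ge\limsup\Theta$. ∎

Whenever $\Theta$ converges, $\mathcal E(\lambda t)-\mathcal E(t)\to\frac r2\log\lambda$ for every $\lambda>0$. Using concavity and letting $\lambda\to1$ from both sides gives
$$t\,\mathcal E'(t)\to r/2.\tag{4.6}$$

### 4.4. The second term of the solution

The limit (4.6) is a case of asymptotic equality in the Cramér–Rao inequality, and this determines the next term.

**Theorem 4.4.** *If $k=0$, then (1.1) holds with $\kappa=\sqrt{2/\pi}\,\ell/\sigma$, where $\sigma^2=\Sigma$.*

*Proof.* We keep the notation of Theorem 2.2. For real $T$ put $\mathsf M_T=\mathbb E[\mathsf M_{\lceil T\rceil}\mid\mathcal G_T]$, which is a function of $(X_0,X_T,\xi)$. Let $X'$ be a copy of $X$, independent of it given $\mathcal G_0$, with martingale $\mathsf M'$. Put
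$$\Lambda=\frac{q^\xi_{T-3}(X_3,X'_T)}{q_T^\xi(X_0,X'_T)},\qquad V=2\sqrt T(\sqrt\Lambda-1).$$
Under the measure $\Lambda\mathbb P$, the variables $(X_0,\xi,X_3,X'_T)$ have the law of $(X_0,\xi,X_3,X_T)$. By (2.3) and (4.6), $T\,\mathbb E[\Lambda\log\Lambda]\to3/2$.

Write $\Lambda\log\Lambda-\Lambda+1=2\omega(\sqrt\Lambda-1)^2$, with $\omega$ a continuous function of $\Lambda$. Then $\omega\ge\frac12$, both $\Lambda$ and $\omega$ tend to $1$ in probability, and $\mathbb E[\omega V^2]\to3$.

For a bounded function $w$ of $(X_0,\xi,X_3)$, let $G_w=w\mathsf M_T'/(\sigma^2\sqrt T)$. The martingale property gives
$$\sqrt T\,\mathbb E[(\Lambda-1)G_w]=\mathbb E[w\mathsf M_3]/\sigma^2.$$
By (4.4) and convergence of the variances, $\mathsf M_T^2/T$ is uniformly integrable. So $G_w^2$ is uniformly integrable under both $\mathbb P$ and $\Lambda\mathbb P$. Hence $\|(\sqrt\Lambda-1)G_w\|_2\to0$ and $\mathbb E[G_w^2/\omega]\to\mathbb Ew^2/\sigma^2$.

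Since $\sqrt T(\Lambda-1)=V+\frac12V(\sqrt\Lambda-1)$, we get $\mathbb E[VG_w]\to\mathbb E[w\mathsf M_3]/\sigma^2$. Therefore
$$\mathbb E\big[\omega(V-G_w/\omega)^2\big]\to3-\frac{2\,\mathbb E[w\mathsf M_3]}{\sigma^2}+\frac{\mathbb Ew^2}{\sigma^2}=\frac{\|w-\mathsf M_3\|_2^2}{\sigma^2}.$$
Letting $w\to\mathsf M_3$ in $L^2$, we conclude that
$$\Lambda-1=\frac{\mathsf M_3\mathsf M'_T}{\sigma^2T}+o(T^{-1/2})\quad\text{in }L^1 .$$

Multiply by the bounded variable $F$, integrate over $X_3$, and rename $X'$ as $X$. This gives, in $L^1$,
$$\mathbb E[F\mid\mathcal G_0,X_T]-\mathbb E[F\mid\mathcal G_0]=\frac{\beta\,\mathsf M_T}{\sigma^2T}\int_M f(x)K(x,\xi)\big(c(X_0,x)-3\ell\big)dx+o(T^{-1/2}).\tag{4.7}$$
For $f=p_2-p_1$ the integral equals $\ell$, because $c$ has drift $\ell$. Define
$$\psi(\xi)=\frac1\ell\int_M\big(u(1)-\varphi(\xi)p_1\big)(x)\,K(x,\xi)\,c(X_0,x)\,dx .$$
This lies in $L^2$, because $c(X_0,X_3)$ does. It does not depend on $X_0$, by (4.2) and the identity $\int(u(1)-\varphi p_1)K=0$.

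Thus (4.7) reads
$$B_1-B_0=\frac{\ell\beta\,\mathsf M_T}{\sigma^2T}+o(T^{-1/2}),\qquad A-\varphi B_0=\psi\,\frac{\ell\beta\,\mathsf M_T}{\sigma^2T}+o(T^{-1/2}).$$
By (2.4), the first error is also $O(T^{-1/2})$ in $L^2$. So it remains $o(T^{-1/2})$ in $L^1$ after multiplication by $\psi$. Hence
$$\|A-\varphi B_0-\psi(B_1-B_0)\|_1=o(T^{-1/2}).$$
Conditioning on $(X_0,X_T)$ gives the first part of (1.1). Finally $\Psi(X_T)\to\psi$ in $L^2$, so by (4.4),
$$\sqrt T\,\|\Psi(X_T)(B_1-B_0)\|_1\to\kappa\,\mathbb E[\beta|\psi|]=\kappa\|\psi\|_{L^1(\nu_o)}.\qquad∎$$

## 5. Convergence with rates

**Lemma 5.1.** *If there is a coordinate with $\ell\ne0$, then (c) holds.*

*Proof.* Let $\chi$ be a smooth probability density supported in the interior of $D$, and let $u_0=\Delta\chi$. Then $\Phi=0$ and $u(t)=\partial_tP_t\chi$.

Let $s=\lceil C\sqrt n\rceil$ with $C$ large. By Lemma 3.1 and Chebyshev's inequality, $\|P_{n+s}\chi-P_n\chi\|_{L^1}\ge1$ for large $n$. Since $\|u(t)\|_{L^1}$ is nonincreasing, $\|u(n)\|_{L^1}\ge1/s$. ∎

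**Proof of Theorem 1.2.** Part (a) is Theorem 4.3 together with (4.6). Part (b) then follows from Theorem 2.2, part (c) from Lemma 5.1, and (1.1) from Theorem 4.4. ∎

**Proof of Theorem 1.1.** We use Eberlein's splitting theorem and rank rigidity [Eb, EH, Ba]. They give a Riemannian decomposition
$$M=\mathbb R^j\times S\times M_1\times\dots\times M_l,$$
in which some factors may be absent. Here $S$ is symmetric of non-compact type. Each $M_i$ has rank one, and its isometry group is discrete, cocompact, not virtually cyclic, and contains a rank one isometry. Such a group is acylindrically hyperbolic [Si, Os].

Both $H$ and the rank are additive over the factors. So the expansion of $H$ follows from the Gaussian formula on $\mathbb R^j$, Corollary 3.4 and Theorem 1.2. Then (4.6) completes (a), and Theorem 2.2 gives (b).

If $M$ is flat, (c) holds with $u_0=\partial_1\chi$, for any compactly supported smooth probability density $\chi$. Otherwise some factor has a coordinate with $\ell\ne0$. For $S$, this is because Brownian motion escapes linearly. Take $\chi$ to be a product and apply the proof of Lemma 5.1 to that marginal. ∎

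**Proof of Corollary 1.3.** We may pass to finite covers. By [MO, Theorem 2.8 and Corollary 2.9], either the fundamental group is acylindrically hyperbolic or the manifold is Seifert fibred, and these cases exclude each other.

In the second case a finite cover is a circle bundle over a closed hyperbolic surface. Its group is a central extension of the surface group by $\mathbb Z$. The Euler class is bounded, which provides the quasimorphism $\mathsf q$. Apply Theorem 1.2. ∎

**Proof of Theorem 1.4.** The bound on $\operatorname{Err}$ is Theorem 2.2. The maps $u_0\mapsto u(t)$ and $u_0\mapsto\Phi p_t$ are $L^1$ contractions, so convergence for all data follows by density.

Parts 2 and 3 follow from Lemma 3.1 and Propositions 3.3 and 3.5. Concavity gives $\mathcal E'(t)\lesssim t^{-1}\log t$ for $t\geq2$, and integrating Theorem 2.2 gives the bound on $\int_2^T\operatorname{Err}$.

For part 1, non-amenability implies a spectral gap [Br], so $\sum_i\mathbb P(\gamma_i=\gamma_0)<\infty$. Use (4.1) with $k=0$, $t=1$ and $N=\lfloor\sqrt n\rfloor$. This gives
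$$\mathcal E(2n)+C\ge\mathsf S(\gamma_\tau\mid X)-\mathsf S(\gamma_{\tau-1,\tau})\ge\log N-\log\mathbb E\,\#\{j:\gamma_j=\gamma_\tau\}-C.$$
The last expectation is bounded by stationarity. ∎

## A. Appendix

### A.1. Escape in the hyperbolic space

**Lemma A.1.** *In the setting of Section 3.2, $\mathbb P(d(y,\gamma_ny)\le cn)\le Ce^{-cn}$. Moreover, for each $l$, with probability at least $1-Ce^{-cL}$,*
$$(\gamma_{l,l\pm L}y\,|\,\gamma_{l,l\pm i}y)\ge cL-C\qquad\text{for all }i\ge L\text{ with }l\pm i\ge0 .$$

*Proof.* By [Go, Theorem 1.1], a non-elementary random walk $w_j$ on a hyperbolic space satisfies $\mathbb P(d(y,w_jy)\le c_0j)\le e^{-c_0j}$ for some $c_0>0$. Apply this to the walk at reset times, and fix a small $\theta>0$. Outside an exponentially small event, the following all hold.

- There are at least $\epsilon_0n/2$ resets before time $n$.
- We have $d(y,w_jy)>c_0j$ for all $j\ge\epsilon_0n/2$.
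- The last $\lceil\theta n\rceil$ steps contain a reset and have total length at most $C\theta n$, with $C$ independent of $\theta$.

For $\theta$ small this proves the first assertion.

Put $y_i=\gamma_{l,l\pm i}y$. By stationarity and a union bound, we may assume that $d(y,y_i)\ge ci$ and $d(y_i,y_{i+1})\le ci/2$ for all $i\ge L$. Then $(y_i|y_{i+1})\ge ci/2$. For small $\alpha>0$, the chain inequality behind the visual metric [GH, Chapter 7] gives
$$e^{-\alpha(y_L|y_i)}\le C\sum_{L\le j<i}e^{-\alpha(y_j|y_{j+1})}.$$
The second assertion follows. ∎

### A.2. Time spent in an interval

**Lemma A.2.** *In the proof of Theorem 4.3, $\mathbb E\log^+(\ell_0R_L/L)\to0$ as $L\to\infty$, uniformly in $n$ and $N$.*

*Proof.* Condition on $\tau$. By Doob's inequality on dyadic ranges, the event
$$|\mathsf M_j-\mathsf M_\tau|\le\theta\max\{|j-\tau|,\lambda\}\quad\text{for all }j\ge0$$
fails with probability at most $C/(\theta^2\lambda)$. Take $\theta=L^{-1/4}\le\ell_0/2$ and $\lambda=2xL/\ell_0$, with $x\ge1$.

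The interval $[Y^0-L,Y^0]$ contains $\zeta_\tau^0$. So on this event, every $j$ counted by $R_L$ satisfies $|j-\tau|\le\lambda$. The corresponding numbers $j\ell_0$ then lie in an interval of length $L+2\theta\lambda$. Hence
$$\mathbb P\big(\ell_0R_L/L>1+CxL^{-1/4}\big)\le C/x\qquad(x\ge1),$$
and dominated convergence gives the result. ∎

## References

[ALSW] B. Anderson-Sackaney, T. de Laat, E. Samei, M. Wiersma, *Entropies and Poisson boundaries of random walks on groups with rapid decay*, arXiv:2410.19689.

[APZ] J.-P. Anker, E. Papageorgiou, H.-W. Zhang, *Asymptotic behavior of solutions to the heat equation on noncompact symmetric spaces*, J. Funct. Anal. 284 (2023).

[Ba] W. Ballmann, *Lectures on Spaces of Nonpositive Curvature*, Birkhäuser, 1995.

[BDKY] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, *Disorder, entropy and harmonic functions*, Ann. Probab. 43 (2015).

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

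[Bo] A. Borel, *Compact Clifford–Klein forms of symmetric spaces*, Topology 2 (1963).

[Br] R. Brooks, *The fundamental group and the spectrum of the Laplacian*, Comment. Math. Helv. 56 (1981).

[CGM] J. A. Cañizo, A. Gárriz, D. A. Marín, *Sharp asymptotic behaviour of symmetric and non-symmetric solutions of the Heat Equation in the Hyperbolic Space*, arXiv:2604.13669.

[CFFT] K. Chawla, B. Forghani, J. Frisch, G. Tiozzo, *The Poisson boundary of hyperbolic groups without moment conditions*, arXiv:2209.02114; see also arXiv:2509.02500.

[Eb] P. Eberlein, *Isometry groups of simply connected manifolds of nonpositive curvature II*, Acta Math. 149 (1982).

[EH] P. Eberlein, J. Heber, *A differential geometric characterization of symmetric spaces of higher rank*, Publ. Math. IHÉS 71 (1990).

[EK] A. Erschler, A. Karlsson, *Homomorphisms to $\mathbb R$ constructed from random walks*, Ann. Inst. Fourier 60 (2010).

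[Fu] H. Furstenberg, *A Poisson formula for semi-simple Lie groups*, Ann. of Math. 77 (1963).

[GH] É. Ghys, P. de la Harpe (eds.), *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

[Go] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunis. J. Math. 4 (2022).

[GPZ] A. Grigor'yan, E. Papageorgiou, H.-W. Zhang, *Asymptotic behavior of the heat semigroup on certain Riemannian manifolds*, in *From Classical Analysis to Analysis on Fractals*, Birkhäuser, 2023.

[HH] P. Hall, C. C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.

[K1] V. A. Kaimanovich, *Brownian motion and harmonic functions on covering manifolds. An entropy approach*, Soviet Math. Dokl. 33 (1986).

[K2] V. A. Kaimanovich, *Measure-theoretic boundaries of Markov chains, 0–2 laws and entropy*, in *Harmonic Analysis and Discrete Potential Theory*, Plenum, 1992.

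[K3] V. A. Kaimanovich, *The Poisson formula for groups with hyperbolic properties*, Ann. of Math. 152 (2000).

[Kn] G. Knieper, *On the asymptotic geometry of nonpositively curved manifolds*, Geom. Funct. Anal. 7 (1997).

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[MT] J. Maher, G. Tiozzo, *Random walks on weakly hyperbolic groups*, J. Reine Angew. Math. 742 (2018).

[MS] P. Mathieu, A. Sisto, *Deviation inequalities for random walks*, Duke Math. J. 169 (2020).

[MO] A. Minasyan, D. Osin, *Acylindrical hyperbolicity of groups acting on trees*, Math. Ann. 362 (2015).

[Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[Pa] E. Papageorgiou, *$L^p$ asymptotics for the heat equation on symmetric spaces for non-symmetric solutions*, Int. Math. Res. Not. (2025).

[Si] A. Sisto, *Contracting elements and random walks*, J. Reine Angew. Math. 742 (2018).

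[Va] J. L. Vázquez, *Asymptotic behaviour for the heat equation in hyperbolic space*, Comm. Anal. Geom. 30 (2022).
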